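\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsthm,amsmath,amssymb,tikz,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Bochner-Riesz Means for Hermite Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical index for the Bochner-Riesz means of Hermite expansions on $L^p(\R^d)$, for every $1\le p\le\infty$, when $d=2,3,4$. It is the larger of the Euclidean index and $\frac{d+1}{3}|\frac1p-\frac12|-\frac16$, which matches the lower bound of Lee and Ryu. For $d\ge5$ we obtain the same index outside a short interval of exponents and its dual. When $d\ge3$, part of the range uses the recent solution of the local smoothing conjecture.
\end{abstract}

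\maketitle

\section{Introduction}

Bochner-Riesz means measure how much smoothing an eigenfunction expansion needs in order to converge in $L^p$. The model case is the Fourier integral on $\R^d$, $d\ge2$, where the mean of order $\alpha$ is $(I+\Delta)_+^\alpha$. The Bochner-Riesz conjecture predicts that this operator is bounded on $L^p(\R^d)$ for
\[
\alpha>\alpha_0(p):=\max\Big\{d\Big|\frac1p-\frac12\Big|-\frac12,\,0\Big\}.
\]
Carleson and Sj\"olin \cite{CS} proved this in the plane. In higher dimensions it follows from the local smoothing conjecture for the wave equation \cite{Sog}, whose proof appears in the recent preprint \cite{OAI}; see also \cite{Wan}.

We study the same question for the Hermite operator $H=-\Delta+|x|^2$ on $\R^d$. Its eigenvalues are $[k]:=2k+d$, $k\ge0$, and we write $P_k$ for the corresponding orthogonal projections. The Bochner-Riesz means of $H$ are
\[
S^\alpha_\lambda(H)=\sum_{k=0}^\infty\Big(1-\frac{[k]}{\lambda}\Big)_+^\alpha P_k,\qquad\lambda>0 .
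\]
The problem is to decide for which $\alpha$ one has
\begin{equation}\label{main}
\sup_{\lambda>0}\|S^\alpha_\lambda(H)\|_{L^p\to L^p}<\infty .
\end{equation}
For $p<\infty$, this is equivalent to the $L^p$ convergence of $S^\alpha_\lambda(H)f$ to $f$ for all $f\in L^p(\R^d)$.

The case $d=1$ was treated by Askey and Wainger \cite{AW} and by Thangavelu \cite{Th89}. For $d\ge2$, transplantation \cite{KST} shows that $\alpha\ge\alpha_0(p)$ is necessary, and $\alpha_0(p)$ was long expected to be the critical index. Put $\tilde p=\max\{p,p'\}$. Thangavelu \cite{Th89} confirmed this expectation for $\tilde p=\infty$, and Karadzhov \cite{Kar} for $\tilde p\ge 2d/(d-2)$. Lee and Ryu then showed that it is false in general. Set
\[
\alpha_1(p):=\frac{d+1}{3}\Big|\frac1p-\frac12\Big|-\frac16,\qquad
\alpha(p):=\max\{\alpha_0(p),\alpha_1(p)\}.
\]

\begin{theorem}\cite{LR}\label{thm:LR}
Let $d\ge2$, $1\le p\le\infty$ and $\alpha\ge0$. If \eqref{main} holds, then $\alpha\ge\alpha(p)$.
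\end{theorem}

The corrected Bochner-Riesz conjecture for Hermite expansions is therefore that \eqref{main} holds for every $\alpha>\alpha(p)$. As far as we know, it has not been verified for any $p\ne2$ outside Karadzhov's range, even for $d=2$. More is known for localized operators. Thangavelu \cite{Th98} obtained sharp bounds on fixed compact sets in the Stein-Tomas range. Lee and Ryu \cite{LR} obtained them in a larger range, for kernels truncated away from the turning sphere $|x|=\sqrt\lambda$ and from the caustics. These truncations remove the region responsible for $\alpha_1(p)$.

Our goal is to prove \eqref{main} without truncation. Define
\[
q_d=\frac{2(d+1)}{d},\qquad
p_d=\begin{cases}2\,\frac{3d+1}{3d-3}&\text{if $d$ is odd},\\[3pt] 2\,\frac{3d+2}{3d-2}&\text{if $d$ is even}.\end{cases}
\]

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $1\le p\le\infty$. Then \eqref{main} holds for all $\alpha>\alpha(p)$ in each of the following cases:
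\begin{enumerate}
\item (Region I) $2\le\tilde p\le q_d$.
\item (Region II) $q_d\le\tilde p\le p_d$ and $d\le4$.
\item (Region III) $p_d\le\tilde p\le\infty$.
\end{enumerate}
In particular, for $d=2,3,4$ the critical index equals $\alpha(p)$ for every $1\le p\le\infty$.
\end{theorem}

\begin{figure}[!ht]
\centering
\begin{tikzpicture}[x=1.3cm,y=0.9cm]
\draw[->] (0,0)--(6.8,0) node[right] {$\frac1p$};
\draw[->] (0,0)--(0,3.6) node[above] {$\alpha$};
\draw[very thick] (0,3)--(2,1)--(4,0)--(6,0);
\draw[dashed] (2,1)--(3,0);
\draw[dotted] (2,1)--(2,0);
\node[left] at (0,3) {$\frac{d-1}2$};
\node[below] at (2,0) {$\frac{2d-3}{4d-2}$};
\node[below] at (3,0) {$\frac{d-1}{2d}$};
\node[below] at (4,0) {$\frac1{q_d}$};
\node[below] at (6,0) {$\frac12$};
\end{tikzpicture}
\caption{The index $\alpha(p)$ for $p\ge2$. The dashed segment belongs to the graph of the Euclidean index $\alpha_0(p)$.}
\end{figure}

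Let us explain the scope of this result. By Theorems \ref{thm:LR} and \ref{thm:main}, in every dimension $d\ge2$ the bound \eqref{main} holds for all $\alpha>0$ exactly when $\frac{2(d+1)}{d+2}\le p\le\frac{2(d+1)}{d}$. The restriction in Region II arises because the graph of $\alpha(p)$ has a corner at $p=\frac{4d-2}{2d-3}$, which lies in Region III only when $d\le4$. For $d\ge5$ we do not settle the range $q_d<\tilde p<p_d$. We also do not consider $\alpha=\alpha(p)$.

The case $d=2$, and Region III in all dimensions, use only refereed results. For $d\ge3$, Regions I and II use in addition the restriction estimate in $\R^{d+1}$ (Theorem \ref{thm:restr}), which rests on the preprint \cite{OAI}.

The proof also gives bounds for a single spectral projection.

\begin{theorem}\label{thm:proj}
Let $d$ and $p$ be as in one of the cases of Theorem \ref{thm:main}. Then $\|P_k\|_{L^p\to L^p}\le C_\epsilon[k]^{\alpha(p)+\epsilon}$ for every $\epsilon>0$.
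\end{theorem}

The plan of the proof has parallels in the work of Bagchi, Molla and Singh \cite{BMS} on bilinear Bochner-Riesz means for Grushin operators, which builds on \cite{BGSY,MM,Nie}. They expand a multiplier of a sum of commuting operators into products of one-variable operators. They then split the degenerate region dyadically, localize each piece on boxes of an adapted shape, and pay for the volume of the boxes with a weighted Plancherel estimate. Here the commuting operators are the $d$ one-dimensional oscillators, and the degenerate region is the turning sphere. The dyadic scales near this sphere are those of Koch and Tataru \cite{KT}.

Two difficulties have to be overcome. First, the input may lie far from a box at the turning sphere. We transport the box backwards by the Hermite flow and use the weighted Plancherel estimate to control the overlap of the transported boxes. This produces exactly the exponent $\alpha_1(p)$. Second, the kernel has caustics, where the standard theorems on oscillatory integrals do not apply. We remove them by inserting a separate auxiliary parameter into each one-dimensional factor. On average over these parameters, the $L^p$ norm of the input is essentially preserved for $2\le p\le4$. This step uses the link between restriction and local smoothing for the Schr\"odinger equation found by Carbery \cite{Car} and Rogers \cite{Rog}. After that we can apply \cite{GHI}, as Lee and Ryu do away from the caustics.

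Section \ref{sec:prelim} collects preliminary material, and Section \ref{sec:kernel} contains the weighted Plancherel and kernel estimates. In Section \ref{sec:proof} we reduce Theorem \ref{thm:main} to a local claim at four exponents, which is verified in Sections \ref{sec:low} and \ref{sec:high}. Theorem \ref{thm:proj} is proved in Section \ref{sec:proj}.

We write $A\lesssim B$ for $A\le CB$. The constant may depend on $d$, $p$, $\alpha$, an arbitrarily small $\epsilon>0$ and fixed bounds for cutoff functions, but never on scale parameters. We set $D=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. A unit cube in $\R^n$ is a translate of $[0,1]^n$.

\section{Preliminaries}\label{sec:prelim}

For $0<h\le1$, let $\mathcal F_hf(\xi)=(2\pi h)^{-d/2}\int e^{-ix\cdot\xi/h}f(x)\,dx$ and
\[
\sigma(x,hD)f(x)=(2\pi h)^{-d/2}\int e^{ix\cdot\xi/h}\sigma(x,\xi)\mathcal F_hf(\xi)\,d\xi .
\]
If $\sigma$ ranges over a bounded subset of $C_c^\infty$, these operators are uniformly bounded on every $L^p$. Put
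\[
H_h=|hD|^2+|x|^2,\qquad W_h(\theta)=e^{-i\theta H_h/2h},\qquad \Omega_h=(1+H_h)^{-1}.
\]
A dilation conjugates $H_h$ to $hH$. The Hermite eigenfunctions of $H_h$ are also eigenfunctions of $\mathcal F_h$. The operator $W_h(\theta)$ is a tensor product of $d$ one-dimensional copies, $W_h(2\pi)=(-1)^d$, and
\begin{equation}\label{rot}
\begin{aligned}
W_h(\theta)^{-1}\,x\,W_h(\theta)&=x\cos\theta+hD\sin\theta,\\
W_h(\theta)^{-1}\,hD\,W_h(\theta)&=-x\sin\theta+hD\cos\theta .
\end{aligned}
\end{equation}
The heat kernel of $H_h$ is dominated by that of $|hD|^2$, so $\Omega_h$ is a contraction on $L^\infty$. Writing $x_j$ and $hD_j$ in terms of creation and annihilation operators, one sees that $\Omega_h^{d+1}\langle hD\rangle^2\langle x\rangle^{2d}$ is bounded on $L^2$ uniformly in $h$. Thus
\begin{equation}\label{omega}
\|\Omega_h^{d+1}f\|_2\lesssim\|\langle x\rangle^{-2d}\langle hD\rangle^{-2}f\|_2 .
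\end{equation}

Fix $\chi\in C_c^\infty(\{|x|<3\})$ equal to $1$ for $|x|\le2$, and let $\mathcal X=\chi(x)\chi(hD)$.

\begin{lemma}\label{lem:outer}
If $|F|\le1$ and $F$ vanishes on $(1,\infty)$, then $\|(I-\mathcal X)F(H_h)\|_{L^p\to L^p}\lesssim1$ for $2\le p\le\infty$.
\end{lemma}

\begin{proof}
The operator $F(H_h)$ is a sum of $O(h^{-d})$ operators $f\mapsto c\langle f,e\rangle e$, where $|c|\le1$ and $e$ is a normalized Hermite function with eigenvalue at most $1$. Mehler's formula for the kernel of $e^{-H_h/h}$ on the diagonal gives
\[
|e(x)|^2\lesssim h^{-d/2}e^{(1-|x|^2\tanh1)/h}\le h^{-d/2}e^{-|x|^2/2h},\qquad|x|\ge2 .
\]
The same bound holds for $\mathcal F_he$. Hence $\|e\|_{p'}\lesssim1$, and the Hausdorff-Young inequality gives $\|(I-\mathcal X)e\|_p=O(h^N)$ for every $N$.
\end{proof}

The next lemma recovers the modulus of a propagator from its action on the position operator. Let
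\[
\mathcal Ef(Y,S)=\int_{\R^n}e^{i(S|z|^2-Y\cdot z)}f(z)\,dz,\qquad(Y,S)\in\R^n\times\R .
\]

\begin{lemma}\label{lem:mod}
Let $Z$ be a unitary operator on $L^2(\R^n)$ which maps the Schwartz space onto itself. Suppose that $Z^{-1}xZ=Ax+BhD+b$, where $A,B\in\R$ and $b\in\R^n$. Then
\[
|Zf(x)|=\begin{cases}(2\pi h|B|)^{-n/2}\big|\mathcal Ef\big(\frac{x-b}{hB},\frac A{2hB}\big)\big|&\text{if }B\ne0,\\[3pt]
|A|^{-n/2}\big|f\big(\frac{x-b}A\big)\big|&\text{if }B=0.\end{cases}
\]
\end{lemma}

\begin{proof}
Without the absolute values, the right side defines a unitary operator $Z_0$. A direct computation gives $Z_0^{-1}xZ_0=Ax+BhD+b$. So $ZZ_0^{-1}$ commutes with $x_1,\dots,x_n$, and is therefore multiplication by a function of modulus one.
\end{proof}

We use two external theorems. The first is due to Guth, Hickman and Iliopoulou. The cases $d=2$ and $d=3$ go back to H\"ormander \cite{Hor} and Lee \cite{Lee}.

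\begin{theorem}\cite[Theorem 1.2]{GHI}\label{thm:GHI}
Let $b\in C_c^\infty(\R^d\times\R^{d-1})$, and let $\Phi(x,y')$ be real and smooth near the support of $b$. Assume that there $\partial_x\partial_{y'}\Phi$ has rank $d-1$ and each hypersurface $y'\mapsto\nabla_x\Phi(x,y')$ has definite second fundamental form. Then, for $p\ge p_d$ and $0<h\le1$,
\[
\Big\|\int e^{i\Phi(\cdot,y')/h}b(\cdot,y')g(y')\,dy'\Big\|_{L^p(\R^d)}\lesssim h^{d/p-\epsilon}\|g\|_{L^p(\R^{d-1})}.
\]
\end{theorem}

The constant is uniform when $\Phi$ and $b$ range over bounded sets in $C^\infty$, the supports stay bounded, and the two hypotheses hold uniformly; see the reductions in \cite[Section 4]{GHI}.

\begin{theorem}\label{thm:restr}
Let $n\ge1$ and $r>q_n=2(n+1)/n$. Then $\|\widehat{g\,d\sigma}\|_{L^r(\R^{n+1})}\lesssim\|g\|_{L^r(\mathbb S^n)}$.
\end{theorem}

For $n=1$ this is classical \cite{Zyg}. For $n\ge2$ it follows from the local smoothing estimate of \cite{OAI},
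\[
\|e^{it\sqrt{-\Delta}}f\|_{L^{q_n}(\R^{n+1}\times[1,2])}\lesssim\|\langle D\rangle^\epsilon f\|_{L^{q_n}(\R^{n+1})}.
\]
Indeed, local smoothing implies the Euclidean Bochner-Riesz conjecture \cite{Sog}, which implies Theorem \ref{thm:restr} by Tao \cite{Tao}. We need the following form for the paraboloid.

\begin{lemma}\label{lem:par}
If $f$ is supported in a unit cube of $\R^n$ and $\Lambda\ge1$, then
\[
\|\mathcal Ef\|_{L^{q_n}(\R^n\times[-\Lambda,\Lambda])}\lesssim\Lambda^\epsilon\|f\|_{q_n}.
\]
\end{lemma}

\begin{proof}
Translating $f$ only translates $|\mathcal Ef(\cdot,S)|$, so we may take the cube to be $[0,1]^n$. Let $\delta=(4n\Lambda)^{-1/2}$ and $\psi(z)=2\delta^{-2}(1-\sqrt{1-\delta^2|z|^2})=|z|^2+O(\Lambda^{-1})$. Rescaling Theorem \ref{thm:restr} on a cap of size $\delta$ gives
\[
\Big\|\int e^{i(S\psi(z)-Y\cdot z)}f(z)\,dz\Big\|_{L^r(\R^{n+1})}\lesssim\delta^{-n+(2n+2)/r}\|f\|_r .
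\]
Expanding $e^{iS(|z|^2-\psi(z))}$ in a power series, we get the same bound for $\mathcal Ef$ on $\R^n\times[-\Lambda,\Lambda]$. Interpolate with the $L^2$ bound $O(\Lambda^{1/2})$ given by Plancherel's theorem, and take $r$ close to $q_n$.
\end{proof}

\section{Kernel estimates}\label{sec:kernel}

We begin with a weighted Plancherel estimate. It says that a trajectory away from the origin has speed at most $\nu$ only for a time $O(\nu)$. Smoothing estimates of this type for $H$ are well known; see for instance \cite{BR}.

\begin{proposition}\label{prop:WP}
If $\nu^3\ge h^2$, then
\[
\int_0^{2\pi}\big\||x|\,\langle hD/\nu\rangle^{-2}\,W_h(u)\Omega_hf\big\|_2^2\,du\lesssim\nu\|f\|_2^2 .
\]
\end{proposition}

\begin{proof}
The commutator of $x_j$ with $\langle hD/\nu\rangle^{-2}$ has norm $O(h/\nu)$, and $(h/\nu)^2\le\nu$. Moreover $\langle\xi/\nu\rangle^{-2}\le\langle\xi_j/\nu\rangle^{-2}$. By symmetry it is enough to bound
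\[
I=\int_0^{2\pi}\|\langle hD_1/\nu\rangle^{-2}x_1W_h(u)\Omega_hf\|_2^2\,du .
\]
Write $\Omega_hf=\sum_ke_k(x_1)g_k(x_2,\dots,x_d)$, where the $e_k$ are the real normalized one-dimensional Hermite functions, with eigenvalues $E_k=h(2k+1)$. The factors of $W_h(u)$ in $x_2,\dots,x_d$ are unitary and can be dropped. Parseval's identity in $u$ and the invariance of $e_k$ under $\mathcal F_h$ give
\[
I=2\pi\sum_k\|\langle x/\nu\rangle^{-2}he_k'\|_{L^2(\R)}^2\|g_k\|_2^2\lesssim\nu\sum_k\|he_k'\|_\infty^2\|g_k\|_2^2 .
\]
The Sonin function $F=(he_k')^2+(E_k-x^2)e_k^2$ satisfies $F'=-2xe_k^2$. Hence $|F|\le2\|xe_k\|_2\le2E_k^{1/2}$. At a maximum of $|e_k'|$ we have $e_k''=0$, so $(E_k-x^2)e_k=0$ and $(he_k')^2=F$. Therefore $I\lesssim\nu\sum_kE_k^{1/2}\|g_k\|_2^2\le\nu\|f\|_2^2$.
\end{proof}

The next proposition will be used in dimensions $n=1$ and $n=d$.

\begin{proposition}\label{prop:avg}
Let $I$ be an interval of length at most $1$. For $t\in I$, let $Z_t$ be as in Lemma \ref{lem:mod}, with coefficients $A(t),B(t),b(t)$. Suppose that $A,B$ are bounded in $C^1(I)$ and $AB'-A'B=1$. If $2\le p\le q_n$ and $f$ is supported in a unit cube, then
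\[
\Big(\int_I\|Z_tf\|_p^p\,dt\Big)^{1/p}\lesssim h^{-\epsilon}\|f\|_p .
\]
\end{proposition}

\begin{proof}
The case $p=2$ is trivial, so by interpolation we may assume $p=q_n$. The hypotheses imply that $A^2+B^2\sim1$ and that the argument of $A+iB$ has derivative comparable to $1$. Up to finitely many points, $I$ is therefore a union of $O(1)$ intervals on which $B\ne0$. On each of them $S=A/(2hB)$ is monotone, $|dS|=dt/(2hB^2)$ and $|B|\lesssim(1+h|S|)^{-1}$.

Since $np/2=n+1$, Lemma \ref{lem:mod} gives $\|Z_tf\|_p^p=c\,(h|B|)^{-1}\|\mathcal Ef(\cdot,S)\|_p^p$. By Lemma \ref{lem:par},
\[
\int_I\|Z_tf\|_p^p\,dt\lesssim\int_\R\frac{\|\mathcal Ef(\cdot,S)\|_p^p}{1+h|S|}\,dS\lesssim\sum_{k\ge0}2^{-k}(2^k/h)^{\epsilon}\|f\|_p^p\lesssim h^{-\epsilon}\|f\|_p^p .\qedhere
\]
\end{proof}

We now introduce the local operators which will appear after rescaling. Fix $C_0\ge1$ and consider
\begin{equation}\label{V}
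\mathcal L_V=\tfrac12|hD|^2+V,\qquad V(x)=\tfrac\kappa2|x|^2+v\cdot x+v_0,\qquad 0\le\kappa\le C_0,\quad|v|,|v_0|\le C_0 .
\end{equation}
Choose $L=L(C_0)$ so large that, for all such $V$,
\begin{equation}\label{L}
\tfrac L2|\xi|^2-|\xi||\nabla V(x)|\ge1\qquad\text{if }|\xi|\ge\tfrac1{8C_0}\text{ and }|x|\le2C_0 .
\end{equation}
For $s\in[L,L+1]^d$, define the unitary operator
\[
E_sg(x)=e^{i\sum_js_jx_j^2/2h}\,\mathcal F_h^{-1}g(x).
\]
Let $\phi(t,x,y)$ solve
\begin{equation}\label{HJ}
\phi_t+\tfrac12|\nabla_x\phi|^2+V(x)=0,\qquad\phi(0,x,y)=x\cdot y+\tfrac12\textstyle\sum_js_jx_j^2 .
\end{equation}
For small $t$ the solution is a quadratic polynomial in $(x,y)$, whose coefficients satisfy an ordinary differential equation independent of $h$. Fix $t_0=t_0(C_0)\le\frac12$ such that $\phi$ exists for $|t|\le2t_0$, has uniformly bounded coefficients, and satisfies
\begin{equation}\label{hess}
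\phi_{xx}\ge\tfrac L2I,\qquad\|\phi_{xy}-I\|\le\tfrac12 .
\end{equation}

We call $(h,V,a)$ \emph{admissible} if $0<h\le1$, $V$ is as in \eqref{V}, and $a(t,x,\xi)$ is smooth and supported where
\begin{equation}\label{adm}
|t|\le t_0,\qquad|x|,|\xi|\le C_0,\qquad h+|\xi|+\big|\tfrac12|\xi|^2+V(x)\big|\ge1/C_0 .
\end{equation}
It is understood that $a$ ranges over a bounded subset of $C^\infty$. We set
\[
\mathcal T_a=\int a(t,x,hD)\,e^{-it\mathcal L_V/h}\,dt .
\]
The kernel of $\mathcal T_aE_s$ has no caustics, and this gives the following bounds.

\begin{proposition}\label{prop:ker}
For admissible $(h,V,a)$ and $s\in[L,L+1]^d$,
\[
\|\mathcal T_aE_s\|_{L^{p_d}\to L^{p_d}}\lesssim h^{-\alpha_0(p_d)-\epsilon},\qquad\|\mathcal T_aE_s\|_{L^2\to L^\infty}\lesssim h^{-(d-1)/2}.
\]
\end{proposition}

\begin{proof}
Since $\phi$ is quadratic in $x$, we have exactly
\[
e^{-it\mathcal L_V/h}E_sg(x)=(2\pi h)^{-d/2}\gamma(t)\int e^{i\phi(t,x,y)/h}g(y)\,dy,
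\]
where $\gamma(0)=1$ and $\gamma'=-\frac12(\Delta_x\phi)\gamma$. For the same reason,
\[
a(t,x,hD)e^{i\phi/h}=e^{i\phi/h}a^\sharp(t,x,\nabla_x\phi),\qquad a^\sharp=e^{-\frac{ih}2\langle\phi_{xx}\partial_\xi,\partial_\xi\rangle}a .
\]
By Taylor's formula, $a^\sharp=a_N+O(h^N\langle\xi\rangle^{-N})$ for any $N$, where $a_N$ is bounded in $C^\infty$ and supported in the support of $a$. The remainder vanishes for $|x|>C_0$. For $|x|\le C_0$, \eqref{hess} gives $\langle\nabla_x\phi\rangle\sim\langle y\rangle$. So for large $N$ the remainder contributes an operator of norm $O(1)$ in both estimates. It remains to treat the kernel
\begin{equation}\label{ker}
h^{-d/2}\int e^{i\phi(t,x,y)/h}\gamma(t)\,a_N(t,x,\nabla_x\phi)\,dt,
\end{equation}
whose amplitude has bounded support in $(t,x,y)$. The bounds are trivial if $h\ge1/(2C_0)$, so assume $h<1/(2C_0)$.

Write $\xi=\nabla_x\phi$. By \eqref{HJ} and \eqref{adm}, we have $|\xi|+|\phi_t|\ge1/(2C_0)$ on the support of the amplitude. Differentiating \eqref{HJ} and using \eqref{L} and \eqref{hess}, we find
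\[
\phi_{tt}=\langle\phi_{xx}\xi,\xi\rangle+\xi\cdot\nabla V\ge1\qquad\text{if }|\xi|\ge\tfrac1{8C_0}\text{ and }|x|\le2C_0 .
\]
Split the amplitude into $O(1)$ pieces supported in balls of a small fixed radius $\varepsilon_1$. If $|\phi_t|\ge\varepsilon_1$ on the support of a piece, integration by parts shows that its kernel is $O(h^N)$.

Otherwise the support contains a point where $|\phi_t|<\varepsilon_1$, and hence $|\xi|\ge1/(4C_0)$. Then $\phi_{tt}\ge1$ and $|\xi|\sim1$ on a neighborhood of that point whose size does not depend on $\varepsilon_1$. If $\varepsilon_1$ is small, this neighborhood contains a unique critical point $t(x,y)$ for each relevant $(x,y)$. By stationary phase, the piece of \eqref{ker} equals
\[
h^{-(d-1)/2}e^{i\Phi(x,y)/h}b(x,y),\qquad\Phi(x,y)=\phi(t(x,y),x,y),
\]
with $b$ in a bounded subset of $C_c^\infty$. This proves the second estimate.

At the critical point, $\Phi_{xy}=\phi_{xy}-\phi_{xt}\otimes\phi_{ty}/\phi_{tt}$. This is a rank one perturbation of $\phi_{xy}$, so it has $d-1$ singular values that are at least $\frac12$. After permuting the coordinates of $y=(y',y_d)$, the matrix $\Phi_{xy'}$ therefore has rank $d-1$ uniformly on the piece, again provided $\varepsilon_1$ is small. Moreover, \eqref{HJ} gives
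\[
|\nabla_x\Phi(x,y)|^2=-2V(x)\sim1 .
\]
Thus, for fixed $x$ and $y_d$, the map $y'\mapsto\nabla_x\Phi$ parametrizes part of a sphere of radius comparable to $1$. Apply Theorem \ref{thm:GHI} for each $y_d$ and integrate in $y_d$. The resulting norm is $O(h^{-(d-1)/2+d/p_d-\epsilon})$, which is the first estimate.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By duality we may assume $p\ge2$. We first treat $p\in[2,q_d]\cup[p_d,\infty]$, that is, Regions I and III.

\subsection{Step I: Decomposition of $S^\alpha_\lambda(H)$}
We may assume $\lambda\ge1$. Put
\[
h=1/\lambda,\qquad\mathcal L=\tfrac12(H_h-1),\qquad U(t)=e^{-it\mathcal L/h}=e^{it/2h}W_h(t).
\]
A dilation conjugates $S^\alpha_\lambda(H)$ to $(-2\mathcal L)_+^\alpha$. By Lemma \ref{lem:outer}, it suffices to bound $\mathcal X(-2\mathcal L)_+^\alpha$.

Let $m(s)=(2+2s)(-2s)_+^\alpha\chi_0(s)$, where $\chi_0$ is smooth, equals $1$ for $s\ge-\frac12$ and vanishes for $s\le-1$. Then $(-2\mathcal L)_+^\alpha=m(\mathcal L)\Omega_h$, and $|\widehat m^{(k)}(t)|\lesssim_k\langle t\rangle^{-1-\alpha-k}$. Fourier inversion and a dyadic partition of unity in $t$ give
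\begin{equation}\label{dyadic}
m(\mathcal L)=\sum_{R=1,2,4,\dots}R^{-\alpha}\mathcal A_{Rh}[\eta_R],\qquad
\mathcal A_T[\eta]:=\frac1T\int\eta(t/T)U(t)\,dt,
\end{equation}
with $\eta_R$ in a bounded subset of $C_c^\infty([-1,1])$. We shall prove that, for $\eta$ in such a set,
\begin{equation}\label{goal}
\|\mathcal X\mathcal A_T[\eta]\Omega_h\|_{L^p\to L^p}\lesssim R^{\alpha(p)+\epsilon},\qquad R=T/h\ge1 .
\end{equation}
For $\alpha>\alpha(p)$ we can then sum the series \eqref{dyadic}.

It is enough to prove \eqref{goal} for $T\le8$. Indeed, fix $\zeta_0\in C_c^\infty([-8,8])$ with $\sum_{k\in\mathbb Z}\zeta_0(t-2\pi k)=1$. Since $U(2\pi)$ is a scalar of modulus one, for $T>8$ this partition of unity writes $\mathcal A_T[\eta]$ as $T^{-1}$ times a sum of $O(T)$ operators $\mathcal A_8[\tilde\eta]$, with $\tilde\eta$ in a bounded set. As $8/h\le R$, the bound \eqref{goal} follows. From now on $h\le T\le8$.

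\subsection{Step II: Localization near the turning sphere}
Let $\nu_0=\max\{h^{1/3},R^{-1/2}\}$, and let $\nu$ range over $2^k\nu_0$, $k\ge0$. For each $\nu$ set
\[
\tau=\min\{T,\nu\},\qquad r=\tau\nu,\qquad\hbar=\frac h{\tau\nu^2}.
\]
Here $\nu$ is a speed, $\tau$ a time and $r$ a distance. Note that $r\le\nu^2$ and $\hbar\le1$, and that $\hbar=1$ when $\nu=\nu_0$.

Choose $\varphi\in C_c^\infty((-1,16))$ equal to $1$ on $[0,1]$. Put $\varphi_{\nu_0}=\varphi$, and $\varphi_\nu=\varphi-\varphi(16\,\cdot)$ for $\nu>\nu_0$. Choose also $\psi\in C_c^\infty([-1,1]^d)$ whose integer translates sum to $1$. For $z\in r\mathbb Z^d$, define
\[
\sigma_{\nu,z}(x,\xi)=\chi(x)\chi(\xi)\,\varphi_\nu\Big(\frac{(1-|x|^2)^2+|\xi|^4}{\nu^4}\Big)\,\psi\Big(\frac{x-z}r\Big).
\]
Then $\mathcal X=\sum_\nu\mathcal X_\nu$, where $\mathcal X_\nu=\sum_z\sigma_{\nu,z}(x,hD)$. Only $\nu\lesssim1$ contribute, so there are $O(\log2R)$ terms. Fix $\nu$, and keep only those $z$ for which $\sigma_{\nu,z}\not\equiv0$. They satisfy
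\begin{equation}\label{z}
\big||z|^2-1\big|\lesssim\nu^2 .
\end{equation}

Consider the unitary operator $J_zf(x)=r^{d/2}f(z+rx)$. We have
\begin{equation}\label{J}
J_z^{-1}xJ_z=(x-z)/r,\qquad J_z^{-1}\hbar DJ_z=hD/\nu .
\end{equation}
It follows that $J_zU(\tau t)J_z^{-1}=e^{-it\mathcal L_V/\hbar}$, where $\mathcal L_V$ is formed with $\hbar$ in place of $h$ and
\[
V(x)=\frac{|z+rx|^2-1}{2\nu^2}=\frac{\tau^2}2|x|^2+\frac\tau\nu\,z\cdot x+\frac{|z|^2-1}{2\nu^2}.
\]
By \eqref{z}, the coefficients of $V$ are bounded. Similarly $J_z\sigma_{\nu,z}(x,hD)J_z^{-1}=\tilde\sigma(x,\hbar D)$, where
\[
\tilde\sigma(x,\xi)=\chi(z+rx)\chi(\nu\xi)\,\varphi_\nu\big(4V(x)^2+|\xi|^4\big)\psi(x)
\]
lies in a bounded subset of $C_c^\infty$. Either $\hbar=1$, or $4V^2+|\xi|^4\ge\frac1{16}$ on the support of $\tilde\sigma$. So \eqref{V} and the conditions on $(x,\xi)$ in \eqref{adm} hold, with $\hbar$ in place of $h$, for some $C_0=C_0(d)$. This fixes $t_0$.

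Take $\zeta\in C_c^\infty([-t_0,t_0])$ with integral $1$. Then
\[
\mathcal A_T[\eta]=\frac1T\int_{-2T}^{2T}\int\zeta(t)\,\eta\Big(\frac{u+\tau t}T\Big)U(\tau t)\,dt\;U(u)\,du .
\]
Consequently
\begin{equation}\label{piece}
\sigma_{\nu,z}(x,hD)\mathcal A_T[\eta]=\frac1T\int_{-2T}^{2T}J_z^{-1}\,\mathcal T_{a_{z,u}}\,J_zU(u)\,du,
\end{equation}
where $a_{z,u}=\zeta(t)\eta((u+\tau t)/T)\tilde\sigma(x,\xi)$. Since $\tau\le T$, the triple $(\hbar,V,a_{z,u})$ is admissible, uniformly in all parameters.

\subsection{Step III: Estimate of the transported boxes}
For $|u|\le2T$, define $\ell>0$ and a continuous angle $\theta=\theta(u)$ by
\[
\ell\cos\theta=r\cos u,\qquad\ell\sin\theta=\nu\sin u .
\]
Then $\ell\le r+\nu|u|\le3T\nu$. Define the unitary operator $G_{z,u}$ by
\begin{equation}\label{G}
J_zU(u)=W_\hbar(\theta)\,G_{z,u}.
\end{equation}
By \eqref{rot} and \eqref{J},
\[
G_{z,u}^{-1}\,x\,G_{z,u}=U(-u)\,\frac{(x-z)\cos u-hD\sin u}{\ell}\,U(u)=\frac{x-z\cos u}\ell .
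\]
Lemma \ref{lem:mod} now gives $|G_{z,u}f(x)|=\ell^{d/2}|f(z\cos u+\ell x)|$.

\begin{lemma}\label{lem:boxes}
For $2\le p\le\infty$,
\[
\Big(\frac1T\int_{-2T}^{2T}\sum_z\big\|\Omega_\hbar^{d+1}G_{z,u}\Omega_hf\big\|_p^p\,du\Big)^{1/p}\lesssim\Big(\frac\tau T\Big)^{1/p}(T\nu)^{d(\frac12-\frac1p)}\|f\|_p .
\]
\end{lemma}

\begin{proof}
For $p=\infty$ this follows from the formula for $|G_{z,u}f|$, because $\Omega_\hbar$ and $\Omega_h$ are contractions on $L^\infty$. By interpolation it remains to treat $p=2$.

Since $\Omega_\hbar$ commutes with $W_\hbar(\theta)$, the relations \eqref{G}, \eqref{omega} and \eqref{J} give
\[
\sum_z\big\|\Omega_\hbar^{d+1}G_{z,u}\Omega_hf\big\|_2^2\lesssim\int\omega(x)\,\big|\langle hD/\nu\rangle^{-2}U(u)\Omega_hf(x)\big|^2dx,
\]
where $\omega(x)=\sum_z\langle(x-z)/r\rangle^{-4d}$. Clearly $\omega\lesssim1$, so the integral over $|u|\le2T$ is $O(T\|f\|_2^2)$.

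We also have $\omega(x)\lesssim|x|^2+\nu$. This is obvious if $\nu\gtrsim1$ or $|x|\ge\frac14$. If $\nu$ is small and $|x|<\frac14$, then \eqref{z} gives $|z|\ge\frac12$, whence $\omega(x)\lesssim r^{3d}\lesssim\nu$. As $\nu^3\ge h\ge h^2$ and $T\le8$, Proposition \ref{prop:WP} shows that the integral over $|u|\le2T$ is also $O(\nu\|f\|_2^2)$. The smaller of the two bounds is $O(\tau\|f\|_2^2)$, as required.
\end{proof}

\subsection{Step IV: Estimate of $\mathcal X_\nu\mathcal A_T[\eta]\Omega_h$}
We claim that, for admissible $(\hbar,V,a)$, all $\theta\in\R$ and $p\in[2,q_d]\cup[p_d,\infty]$,
\begin{equation}\label{claim}
\|\mathcal T_aW_\hbar(\theta)f\|_p\lesssim\hbar^{-\alpha_0(p)-\epsilon}\|f\|_p\qquad\text{if $f$ is supported in a unit cube,}
\end{equation}
with a constant independent of the cube. Let us first finish the proof under this assumption.

The claim implies that, for every Schwartz function $f$,
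\begin{equation}\label{claim2}
\|\mathcal T_aW_\hbar(\theta)f\|_p\lesssim\hbar^{-\alpha_0(p)-\epsilon}\|\Omega_\hbar^{d+1}f\|_p .
\end{equation}
To see this, write $f=Qg$, where $Q=(1+H_\hbar)^{d+1}\langle x\rangle^{2d}$ and $g=\langle x\rangle^{-2d}\Omega_\hbar^{d+1}f$. Conjugation by $e^{-it\mathcal L_V/\hbar}W_\hbar(\theta)$ acts affinely on $(x,\hbar D)$. Hence
\[
e^{-it\mathcal L_V/\hbar}W_\hbar(\theta)\,Q=Q_t\,e^{-it\mathcal L_V/\hbar}W_\hbar(\theta),
\]
where $Q_t$ is a polynomial in $x$ and $\hbar D$ whose coefficients are bounded together with their $t$-derivatives. Composing $a(t,x,\hbar D)$ on the right with $\hbar D_j$ or $x_j$ replaces $a$ by $\xi_ja$ or $x_ja-i\hbar\partial_{\xi_j}a$, respectively. So $\mathcal T_aW_\hbar(\theta)f=\mathcal T_{\tilde a}W_\hbar(\theta)g$ with $(\hbar,V,\tilde a)$ admissible. Now split $g$ over a tiling by unit cubes and apply \eqref{claim}. The $L^p$ norms of the pieces sum to $O(\|\langle x\rangle^{2d}g\|_p)$, which proves \eqref{claim2}.

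The functions $\sigma_{\nu,z}(x,hD)f$ are supported in the cubes $z+[-r,r]^d$, which have bounded overlap. Also $\|J_z^{-1}f\|_p=r^{-d(1/2-1/p)}\|f\|_p$. Using \eqref{piece}, H\"older's inequality in $u$, \eqref{G}, \eqref{claim2} and Lemma \ref{lem:boxes}, we obtain
\begin{align*}
\|\mathcal X_\nu\mathcal A_T[\eta]\Omega_hf\|_p
&\lesssim r^{-d(\frac12-\frac1p)}\Big(\frac1T\int_{-2T}^{2T}\sum_z\big\|\mathcal T_{a_{z,u}}W_\hbar(\theta)G_{z,u}\Omega_hf\big\|_p^p\,du\Big)^{1/p}\\
&\lesssim\hbar^{-\alpha_0(p)-\epsilon}\Big(\frac T\tau\Big)^{d(\frac12-\frac1p)-\frac1p}\|f\|_p .
\end{align*}
The last exponent equals $3\alpha_1(p)$. Put $K=T/\tau\ge1$, so that $\hbar^{-1}=R\nu^2/K$. If $K=1$, we have $\nu\lesssim1$. If $K>1$, we have $\nu=T/K\le8/K$. In both cases
\[
1\le\hbar^{-1}\lesssim R/K^3 .
\]
In particular $1\le K^3\lesssim R$, and therefore
\[
\|\mathcal X_\nu\mathcal A_T[\eta]\Omega_h\|_{L^p\to L^p}\lesssim R^\epsilon(R/K^3)^{\alpha_0(p)}(K^3)^{\alpha_1(p)}\lesssim R^{\alpha(p)+\epsilon}.
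\]
Summing over the $O(\log2R)$ values of $\nu$ proves \eqref{goal} in Regions I and III.

For Region II, note that $p_2=4$, $p_3=\frac{10}3$ and $p_4=\frac{14}5$. Thus $p_d\le\frac{4d-2}{2d-3}$ for $d\le4$. Hence $\alpha(p)=\alpha_1(p)$ on $[q_d,p_d]$, and this function is affine in $1/p$. Interpolation between $q_d$ and $p_d$ gives \eqref{goal} in Region II.

It remains to prove the claim \eqref{claim}. The function $\alpha_0$ vanishes on $[2,q_d]$ and is affine in $1/p$ on $[p_d,\infty]$. By interpolation, it is enough to consider $p=2,\,q_d,\,p_d,\,\infty$. In the next two sections we write $h$ for $\hbar$.

\section{Proof of the claim (\ref{claim}) for $p=2$ and $p=q_d$}\label{sec:low}

Let $Z_t=e^{-it\mathcal L_V/h}W_h(\theta)$. Since $a(t,x,hD)$ is uniformly bounded on $L^p$,
\[
\|\mathcal T_aW_h(\theta)f\|_p\lesssim\int_{-t_0}^{t_0}\|Z_tf\|_p\,dt .
\]
This settles $p=2$.

The Heisenberg equations for $\mathcal L_V$ and \eqref{rot} give $Z_t^{-1}xZ_t=A(t)x+B(t)hD+b(t)$. Here $A$ and $B$ solve $y''+\kappa y=0$ with
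\[
(A,A')(0)=(\cos\theta,-\sin\theta),\qquad(B,B')(0)=(\sin\theta,\cos\theta).
\]
Their Wronskian is $1$. Proposition \ref{prop:avg} with $n=d$ and H\"older's inequality in $t$ prove the claim for $p=q_d$.

This is the only place where Theorem \ref{thm:restr} is used with $n\ge2$. When $d=2$ it can be avoided: since $\alpha_0(4)=0$, the claim for $q_2=3$ follows by interpolation between $p=2$ and $p_2=4$.

\section{Proof of the claim (\ref{claim}) for $p=p_d$ and $p=\infty$}\label{sec:high}

For $s\in[L,L+1]^d$ put $g_s=E_s^{-1}W_h(\theta)f$. Then
\begin{equation}\label{free}
\mathcal T_aW_h(\theta)f=\mathcal T_aE_s\,g_s\qquad\text{for every }s .
\end{equation}

\subsection{For $p=\infty$}
As $f$ is supported in a unit cube, $\|g_s\|_2=\|f\|_2\le\|f\|_\infty$. The claim follows from \eqref{free} and the second estimate of Proposition \ref{prop:ker}, since $\alpha_0(\infty)=(d-1)/2$.

\subsection{For $p=p_d$}
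We have $g_s=(Z_{s_1}\otimes\dots\otimes Z_{s_d})f$, where $Z_t=\mathcal F_h\,e^{-itx^2/2h}\,W_h(\theta)$ now acts on $L^2(\R)$. By \eqref{rot},
\[
Z_t^{-1}xZ_t=W_h(\theta)^{-1}(hD-tx)W_h(\theta)=A(t)x+B(t)hD,
\]
with $A(t)=-\sin\theta-t\cos\theta$ and $B(t)=\cos\theta-t\sin\theta$. Again $AB'-A'B=1$.

Since $p_d\le4=q_1$, Proposition \ref{prop:avg} applies with $n=1$ and $I=[L,L+1]$. Apply it in one variable at a time. At each stage the function is still supported in unit intervals in the variables not yet treated. By Fubini's theorem,
\[
\Big(\int_{[L,L+1]^d}\|g_s\|_{p_d}^{p_d}\,ds\Big)^{1/p_d}\lesssim h^{-\epsilon}\|f\|_{p_d}.
\]
Hence $\|g_s\|_{p_d}\lesssim h^{-\epsilon}\|f\|_{p_d}$ for some $s\in[L,L+1]^d$. For this $s$, \eqref{free} and the first estimate of Proposition \ref{prop:ker} give
\[
\|\mathcal T_aW_h(\theta)f\|_{p_d}\lesssim h^{-\alpha_0(p_d)-2\epsilon}\|f\|_{p_d}.
\]
This proves the claim \eqref{claim}, and with it Theorem \ref{thm:main}. \qed

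\section{Proof of Theorem \ref{thm:proj}}\label{sec:proj}

By duality assume $p\ge2$, and take $h=1/[k]$. A dilation conjugates $P_k$ to the projection $\Pi$ onto the kernel of $\mathcal L$. The spectrum of $\mathcal L/h$ consists of integers, and $\Omega_h=\frac12$ on the range of $\Pi$. With $\zeta_0$ as in Step I, we get
\[
\Pi=\frac1\pi\int\zeta_0(t)U(t)\,dt\;\Omega_h=\frac8\pi\,\mathcal A_8[\zeta_0(8\,\cdot)]\,\Omega_h .
\]
Now \eqref{goal}, with $R=8[k]$, bounds $\mathcal X\Pi$, and Lemma \ref{lem:outer} bounds $(I-\mathcal X)\Pi$. \qed

\end{document}
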